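\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Bl}{\mathcal B}
\newcommand{\Pre}{\mathcal P}
\newcommand{\pp}{\mathfrak p}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\br}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.3em}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
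\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title[Finite quotients of bounded order]
{Recognizing cusped hyperbolic $3$-manifolds from finite quotients of bounded order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $M$ and $M'$ be nonisometric orientable cusped hyperbolic
$3$-manifolds, each built from at most $n$ ideal tetrahedra. We prove that
their fundamental groups are distinguished by a finite quotient whose order
is at most a tower of exponentials in $n$ of fixed height. More precisely,
an isomorphism between sufficiently deep finite quotients agrees with an
isometry at any prescribed smaller depth. The proof combines an effective
lower bound for the Borel regulator with two convergent formulas for
Eisenstein cocycles. It uses neither virtual fibering nor virtual
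specialness, and gives an independent proof of Xu's genuineness theorem for
cusped manifolds. Consequently, colourings in groups of the same bounded
order distinguish the oriented hyperbolic knots with at most $n$ crossings.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a cusped hyperbolic $3$-manifold, by which we mean a complete,
orientable, noncompact hyperbolic $3$-manifold of finite volume. Its
fundamental group determines it, by Mostow--Prasad rigidity. Xu proved that
the set of finite quotients of this group already determines $M$ among such
manifolds \cite{Xu}. Biswas and Singh used his theorem to recognize
oriented knots from their representations in finite groups \cite{BS}.

These results need all finite quotients at once. As observed in
\cite[Section~9]{BS}, the argument does not say how large a distinguishing
group must be. An exhaustive search terminates, but nothing in the proof
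controls when. We ask at what order the search can be stopped. Write
\[
 \exp_0(x)=x,\qquad \exp_{h+1}(x)=2^{\exp_h(x)}.
\]

\begin{maintheorem}\label{thm:A}
There is an absolute constant $h$ with the following property. Let $M,M'$
be cusped hyperbolic $3$-manifolds having topological ideal triangulations
with at most $n$ tetrahedra. If $M$ and $M'$ are not isometric, then some
finite group of order at most $\exp_h(n)$ is a quotient of exactly one of
$\pi_1(M)$ and $\pi_1(M')$.
\end{maintheorem}

No peripheral marking is assumed. Volume alone cannot replace $n$, since
two Dehn fillings of one manifold along slopes congruent modulo $b!$ have
the same quotients of order at most $b$.

For a finitely generated group $G$, let $G(b)$ be the intersection of its
normal subgroups of index at most $b$, and put
\[
 G_b\ :=\ G/G(b).
\]
This is a finite group, and $(G_B)_b=G_b$ for $B\ge b$.
Theorem~\ref{thm:A} follows from a statement about individual isomorphisms.

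\begin{maintheorem}\label{thm:B}
There is an absolute constant $h$ with the following property. Let
$\Gamma,\Delta$ be the fundamental groups of cusped hyperbolic
$3$-manifolds having ideal triangulations with at most $n$ tetrahedra. Let
$b\ge1$ and $B\ge\exp_h(n+b)$. For every isomorphism
$\Phi:\Gamma_B\to\Delta_B$ there is an isomorphism
$\alpha:\Gamma\to\Delta$ such that $\alpha$ and $\Phi$ induce the same map
$\Gamma_b\to\Delta_b$.
\end{maintheorem}

There are finitely many isomorphisms $\Gamma\to\Delta$ up to conjugation.
Letting $b$ grow and using compactness, we see that every isomorphism
$\widehat\Gamma\to\widehat\Delta$ is induced by a discrete one, up to an
inner automorphism. This is the cusped case of Xu's genuineness theorem
\cite[Proposition~16.3]{Xu}. We do not use that theorem.

The proof has two main parts. The first shows that $\Phi$ matches the two
holonomy representations modulo suitable primes. A priori the holonomy of
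$M$ could correspond to a nondiscrete representation of $\Delta$. We exclude
this by comparing Bloch invariants, and the quantitative input is a lower
bound for the Borel regulator. The second part uses cohomology classes of a
finite cover, one for each cusp. Their periods are algebraic numbers, so
they can be compared through one large prime. The same periods are
absolutely convergent sums over horoballs, dominated by the horoballs near a
basepoint. Hence $\Phi$ takes nearby horoballs to nearby horoballs, and then
short words to short words.

\subsection{Finite representations}

For an oriented knot $K\subset S^3$, let $G_K$ be its group, $\mu_K$ its
meridian and $\lambda_K$ its preferred longitude. For a finite group $Q$ and
$x,z\in Q$, Eisermann's colouring polynomial \cite{Eis} and the one-element
count of \cite{BS} are
\[
 P_Q^x(K)=\sum_{\theta(\mu_K)=x}\theta(\lambda_K)\in\Z[Q],\qquad
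 N_Q(z;K)=\#\{\theta\mid\theta(\mu_K\lambda_K)=z\},
\]
where $\theta$ runs over homomorphisms $G_K\to Q$. Write $K\simeq L$ for
oriented equivalence and $L^\dagger$ for the reversed mirror of $L$.

\begin{maintheorem}\label{thm:C}
There is an absolute constant $h$ such that, for oriented hyperbolic knots
$K,L$ with at most $n$ crossings, the following are equivalent:
\begin{enumerate}
\item $K\simeq L$;
\item $P_Q^x(K)=P_Q^x(L)$ whenever $|Q|\le\exp_h(n)$ and $x\in Q$;
\item $N_Q(z;K)=N_Q(z;L)$ whenever $|Q|\le\exp_h(n)$ and $z\in Q$.
\end{enumerate}
Moreover, if $K$ and $L$ have equally many colourings by every quandle of
order at most $\exp_h(n)$, then $K\simeq L$ or $K\simeq L^\dagger$.
\end{maintheorem}

We do not compute $h$, and the bounds are presumably far from sharp. Closed
manifolds and nonhyperbolic knots are not covered.

\subsection{Relation to earlier works}

Liu proved that finite quotients determine a finite-volume hyperbolic
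$3$-manifold up to finitely many possibilities \cite{Liu1}. Xu removed the
ambiguity \cite{Xu}; see also Hou \cite{Hou}. These arguments pass to
fibered covers, which exist by the theorems of Agol and Wise. Darn\'e
relates quandle colourings to profinite peripheral systems \cite{Dar}. The
quantitative question is studied by Ueki for $F_2$-by-$\Z$ groups
\cite{Ueki}, in the spirit of Bou-Rabee's quantitative residual finiteness
\cite{BR}. We know of no earlier bound, other than the one defined by
searching, for general cusped manifolds or hyperbolic knots.

Several of our tools have precedents. Algebraic representations are matched
through finite quotients in \cite{BMRS}. Liu approached the profinite
invariance of volume through regulators, assuming a conjecture on $p$-adic
regulators \cite{Liu2}. We use reduction at primes $p\equiv-1\pmod\ell$
instead, following Calegari--Garoufalidis--Zagier \cite{CGZ}. Soul\'e used
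explicit reduction theory to bound torsion in $K$-theory \cite{Sou}, and our
regulator bound starts in a similar way. Section~\ref{sec:class} is an
effective form of goodness in the sense of Serre \cite[I.2.6]{Ser}; compare
\cite{CE} for the role of vanishing in characteristic zero. Our cocycles are
periods of Eichler integrals of the kind considered by Ahlfors \cite{Ahl},
and belong to Eisenstein cohomology \cite{Har,LW}. Finally,
Hamilton--Wilton--Zalesskii separate peripheral double cosets by deforming
the hyperbolic structure \cite{HWZ}, and Lemma~\ref{lem:double} is an
effective statement of that type.

After fixing conventions, we match in turn the cusps, the fundamental
classes, the holonomies and the nearby horoballs. The last two sections
construct the discrete isomorphism and deduce the statements about knots.

\section{Conventions and hyperbolic preliminaries}

Throughout, $M$ and $M'$ are oriented cusped hyperbolic $3$-manifolds with
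at most $n$ ideal tetrahedra, $\Gamma=\pi_1(M)$ and $\Delta=\pi_1(M')$.
Objects attached to $M'$ carry a prime.

\subsection{Bounded quantities}

A quantity is \emph{bounded} if it is at most $\exp_h(n)$ for an absolute
$h$. If a statement involves further parameters, such as a level, a radius
or the index of a subgroup, the bound may be $\exp_h$ of the sum of $n$ and
these parameters. We say so when a bound is independent of one of them. The
letter $C$ denotes quantities bounded in terms of $n$ alone. \emph{Large}
means greater than a suitable bounded quantity. Every proof below composes
only an absolute number of bounds.

An algebraic number is bounded if the degree and the coefficients of its
minimal polynomial over $\Z$ are bounded. Boundedly many bounded numbers
generate a field of bounded degree and discriminant, and boundedly many
field operations on them give a bounded number. A nonzero bounded number is
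a unit at all primes of large residue characteristic.

We use effective elimination in the following form \cite{Bro,Hei,KPS}.
Consider a first-order formula in the language of rings, of bounded length
and with bounded algebraic parameters. If it is a sentence, it has the same
truth value over $\C$ as, after reduction, over $\overline\F_p$ for every
large $p$. If it defines a nonempty set, that set contains a bounded point.
If it defines a variety, that variety has boundedly many irreducible
components, each with bounded equations.

\subsection{Cusps and rigid representations}

Let $\rho:\Gamma\to\SL_2(\C)$ lift the holonomy. Let $X\subset\PP^1(\C)$ be
the set of parabolic fixed points, which we call \emph{cusps}, and let
$P_x\cong\Z^2$ be the stabilizer of $x$. For $N\le\Gamma$ put
$N_x=N\cap P_x$. Write $\br vw=\det(v,w)$. Choose vectors $v_x$ spanning the
lines $x\in X$, with $v_{\gamma x}=\pm\rho(\gamma)v_x$. Then
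\[
 \rho(a)w=\pm\bigl(w+t_x(a)\br{v_x}{w}v_x\bigr)\qquad(a\in P_x),
\]
where $t_x$ is an isomorphism of $P_x$ onto a lattice in $\C$.

For a representation $\sigma$ in $\SL_2$ over a field of characteristic
other than $2$, and a cocycle $c$ with values in $\slt$, put
$d_a(c)=\tr(c(a)\sigma(a))$. This is the derivative of the trace of $a$ in
the deformation $\tilde\sigma=(1+\varepsilon c)\sigma$, where
$\varepsilon^2=0$. If $a,a'$ commute and $\sigma(a)$ is parabolic, the
traceless part of $\tilde\sigma(a')$ is a multiple of that of
$\tilde\sigma(a)$. Taking determinants gives
\begin{equation}\label{eq:commute}
 (\tr\tilde\sigma(a'))^2-4=
 \bigl(t(a')/t(a)\bigr)^2\bigl((\tr\tilde\sigma(a))^2-4\bigr),
\end{equation}
where $t$ is the translation parameter. So $d_{a'}$ is a multiple of $d_a$.

\begin{thm}[{\cite[Theorem~0.1]{MP}, \cite[Section~8.8]{Kap}}]\label{thm:coh}
Let $N\le\Gamma$ have finite index.
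\begin{enumerate}
\item For $V=\Sym^2\C^2=\slt$ and $V=\Sym^4\C^2$, the space $H^1(N;V)$ has
dimension $|N\backslash X|$, and $H^2(N;V)$ injects into
$\bigoplus_{x\in N\backslash X}H^2(N_x;V)$.
\item Choose $1\ne a_x\in N_x$ for one $x$ in each $N$-orbit. The traces of
the $a_x$ are local coordinates on the character variety at $\rho|_N$, and
the $d_{a_x}$ form a basis of $H^1(N;\slt)^*$.
\end{enumerate}
\end{thm}

Call $\sigma:\Gamma\to\SL_2(F)$ \emph{parabolic} if every $\sigma(P_x)$ is
noncentral and consists of matrices of trace $\pm2$. The fixed lines then
define an equivariant map $X\to\PP^1(F)$. Call $\sigma$ \emph{rigid} if, in
addition, every cocycle killed by $d_a$ for all peripheral $a$ is a
coboundary. By \eqref{eq:commute} it suffices to test a basis of one cusp
group in each conjugacy class. These cocycles form the tangent space to the
representations in which the basis elements have trace $\pm2$. So the
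conjugacy class of a rigid representation is open in that variety, and dense
in one of its components. By Theorem~\ref{thm:coh}, $\rho$ is rigid.

\subsection{A bounded model}

\begin{lem}\label{lem:model}
One can choose generators of $\Gamma$, a conjugate of $\rho$,
representatives $x_i$ of $\Gamma\backslash X$ and vectors $v_{x_i}$ so that
the following hold:
\begin{enumerate}
\item The generators are the edge generators of an aspherical $2$-complex of
bounded size. Each $P_{x_i}$ has a basis of bounded word length. The end
compactification of $M$ has a triangulation by boundedly many tetrahedra,
each with one ideal vertex, whose lifts are glued by words of bounded length.
\item The matrices of the generators and the vectors $v_{x_i}$ have bounded
algebraic entries.
\item For distinct cusps, $|\br{v_x}{v_y}|\ge1/C$.
\item If $\|v_x\|\le R$, then $x=\gamma x_i$ for some $i$ and some $\gamma$
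of word length bounded in terms of $n$ and $R$.
\end{enumerate}
\end{lem}

\begin{proof}
The volume of $M$ is at most $2n$, and its closed geodesics have length at
least $1/C$ by \cite[Theorem~1.1]{Scu}. Choose the horoballs on whose
boundaries the shortest translation has length $1$. Their interiors are
disjoint by Shimizu's lemma. On the compact core left by removing them, the
injectivity radius is at least $1/C$. A packing argument shows that a subset
of $\mathbb H^3$ of bounded diameter projects onto the core. Choose $o$ in
this subset, and choose the $x_i$ with horoballs at bounded distance from
$o$. A ball of bounded radius about $o$ meets boundedly many horoballs and
contains boundedly many points of $\Gamma o$. The cusp tori have bounded
area, hence bounded diameter.

Let $\Sigma$ be the set of points having at least two nearest horoballs.
This is a $2$-complex of convex polygons, dual to the Epstein--Penner
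decomposition \cite{EP}. Flowing away from the nearest horoball is an
equivariant deformation retraction of $\mathbb H^3$ onto $\Sigma$. Points of
$\Sigma$ lie over the core, so they are within distance $C$ of their nearest
horoballs. The points within bounded distance of two given horoballs form a
set of bounded diameter. Hence the cells of $\Sigma$ have bounded diameter,
and a ball of bounded radius meets boundedly many of them. Take
$\Sigma/\Gamma$ as the $2$-complex. Retracting a geodesic to $\Sigma$ shows
that the word length of $\gamma$ is bounded in terms of $n$ and
$d(o,\gamma o)$. This proves (i), with the barycentric subdivision of the
Epstein--Penner decomposition as the triangulation.

Since $\rho$ is rigid, elimination gives (ii). Shimizu's inequality
$|t_x(a)t_y(a')|\,|\br{v_x}{v_y}|^2\ge1$, for nontrivial $a\in P_x$ and
$a'\in P_y$, gives (iii). The signed distance from the point $o_1$ fixed by
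$\mathrm{SU}(2)$ to the horoball at $x$ is $2\log\|v_x\|$, up to a bounded
error. Thus both $o_1$ and $o$ are at bounded distance from the horoballs at
$x_1$ and $\gamma x_1$, for a generator $\gamma\notin P_{x_1}$. So
$d(o,o_1)\le C$. If $\|v_x\|\le R$, the horosphere at $x$ therefore passes
within bounded distance of $o$. As the cusp tori have bounded diameter,
$x=\gamma x_i$ with $d(o,\gamma o)$ bounded. This gives (iv).
\end{proof}

A cusp is \emph{short} if $\|v_x\|\le C$. By (iii), cusps with
$\|v_x\|\le R$ are $1/(CR^2)$-separated in the chordal metric. Hence
\begin{equation}\label{eq:count}
 \|v_x\|\ge1/C,\qquad \#\{x\mid\|v_x\|\le R\}\le CR^4\quad(R\ge1).
\end{equation}

By elimination, $\Gamma$ and $\Delta$ have boundedly many conjugacy classes
of rigid complex representations. Fix lists $\mathcal R,\mathcal R'$ of
bounded representatives. We represent the discrete faithful classes by the
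sign twists of $\rho$, of $\rho'$ and of their complex conjugates. Fix a
totally imaginary field $E\subset\C$, of bounded degree and discriminant,
containing all these matrices and the cusp vectors. Let $\OO$ be its ring of
integers. For large $p$, every rigid representation over $\overline\F_p$ is
conjugate to the reduction of one on the list.

We record two properties of reduction. First, reducing $\rho$ at a large
prime separates any given distinct elements of bounded length, and any given
distinct cusps of bounded norm. Second, for $p>C$ the values of $t_x$ on a
basis of $P_x$ are $\F_p$-independent in $\OO/p\OO$. Therefore
\begin{equation}\label{eq:cong}
 a\in P_x,\quad\rho(a)\equiv1\pmod{p^j}\quad\Longrightarrow\quad
 a\text{ is a $p^j$-th power in }P_x .
\end{equation}

\section{Finite data and cusps}

The group $\Gamma_b$ embeds in a product of boundedly many groups of order
at most $b$, so its order is bounded. Conversely, a subgroup of index $k$
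contains $\Gamma(k!)$.

An isomorphism $\Phi:\Gamma_B\to\Delta_B$ has \emph{level} $B$. We use it to
identify the two groups, and call their quotients \emph{common quotients}.
Elements of $\Gamma$ and $\Delta$ \emph{correspond} if they have the same
image. Suppose $B$ is large. Boundedly many bounded quotients of $\Gamma$ and
$\Delta$ then factor through one bounded common quotient. A subgroup
$N\le\Gamma$ of bounded index corresponds to a subgroup $N'\le\Delta$. A
homomorphism from $N$ to a group of bounded order has a \emph{partner} on
$N'$, taking the same values on corresponding elements. Using semidirect
products, the same holds for cocycles with values in a module of bounded
order.

For $Q=\Gamma/N$ put $X_Q=N\backslash X$, and write $X_b$ when
$Q=\Gamma_b$. Images in $Q$ or $X_Q$ are indicated by a bar. The stabilizer
of $\bar x$ is the image of $P_x$, so it is abelian. A \emph{peripheral
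isomorphism} of level $b$ is an isomorphism $\Gamma_b\to\Delta_b$ together
with an equivariant bijection $X_b\to X'_b$. It induces one at every lower
level.

\begin{prop}\label{prop:cusps}
If $B$ is large in terms of $n$ and $b$, every isomorphism of level $B$
induces a map $\Gamma_b\to\Delta_b$ that is part of a peripheral isomorphism.
\end{prop}

\begin{proof}
Let $Q$ be a bounded common quotient.

\emph{Equality of characters.}
Let $H\le Q$ have preimages $N,N'$. Let $\bar\rho$ be the reduction of
$\rho$ at a large prime, with bounded residue field $k$, and let $\theta$ be
its partner. By Theorem~\ref{thm:coh},
\[
 |H\backslash X_Q|=\dim H^1(N;\Ad\bar\rho)=\dim H^1(N';\Ad\theta).
\]
By Poincar\'e duality, the image of the last space in the cohomology of the
boundary has half the dimension of that cohomology, namely
$\sum_{x\in N'\backslash X'}\dim H^0(N'_x;\Ad\theta)$. An abelian subgroup
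of $\SL_2(k)$ centralizes a nonzero traceless matrix. Hence
$|H\backslash X_Q|\ge|H\backslash X'_Q|$, and equality holds by symmetry.
Apply this to cyclic subgroups. By Burnside's formula and induction on the
order, each element of $Q$ has equally many fixed points in $X_Q$ and $X'_Q$.

\emph{Isolating a cusp.}
We claim that there is a bounded quotient $Q^+$ of $\Gamma$, mapping onto
$Q$, with the following property. Each $P_{x_i}$ has an element $a_i$ whose
fixed points in $X_{Q^+}$ all lie over $\bar x_i\in X_Q$.

Let $N$ be the kernel of $\Gamma\to Q$, and choose $1\ne a_i\in N_{x_i}$ of
bounded length. Let $N^+\le N$ be normal of bounded index in $\Gamma$, and
killed by $\bar\rho$ and by all cocycles $N\to\slt(k)$. Put
$Q^+=\Gamma/N^+$. If $a_i$ fixes $N^+y$, then $a_i\in aN^+$ for some
$a\in N_y$, and so $d_{a_i}=d_a$. Theorem~\ref{thm:coh}(ii) remains true on
the level of tangent spaces over $k$. With \eqref{eq:commute}, it forces
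$Ny=Nx_i$. This proves the claim. The property persists when $Q^+$ is
enlarged, so we may take $Q^+$ to be common and to work for both manifolds.

\emph{Comparing stabilizers.}
By the first step applied to $Q^+$, the element $a_i$ fixes a point of
$X'_{Q^+}$. The stabilizer of that point commutes with $a_i$. It therefore
preserves the fixed set of $a_i$ in $X_{Q^+}$, and its image in $Q$ fixes
$\bar x_i$. Thus every point stabilizer of $X_Q$ contains one of $X'_Q$, and
conversely.

Choose $Q$ mapping onto $\Gamma_b$ and onto the group $Q^+$ attached to the
trivial quotient. Then a point stabilizer of $X_Q$ fixes no point in another
orbit, and likewise for $X'_Q$. In a chain
$\Stab(x)\supseteq\Stab(x')\supseteq\Stab(y)$, the points $x,y\in X_Q$ must
lie in one orbit, so the three groups are equal. Hence $X_Q$ and $X'_Q$ have
the same conjugacy classes of stabilizers, each occurring for exactly one
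orbit. They are isomorphic $Q$-sets, and an isomorphism descends to level
$b$.
\end{proof}

\section{Fundamental classes at a finite level}\label{sec:class}

In this section $\ell$ is a prime that is large in terms of $n$ alone.
Bounds may depend on $\ell$.

\subsection{Killing classes of degree two}

\begin{lem}\label{lem:good}
For each $b$ there is a bounded $b'\ge b$ such that restriction
$H^q(\Gamma(b);\F_\ell)\to H^q(\Gamma(b');\F_\ell)$ is zero for all $q>0$.
\end{lem}

\begin{proof}
This is clear for $q=1$, and the groups vanish for $q>2$. Each cusp group
has nonzero image in $H_1(M;\Q)$. So there is $\varphi:\Gamma\to\Z$, bounded
on the generators and nonzero on every cusp group. Let $N$ be the subgroup
of $\Gamma(b)$ on which $\rho\equiv1\pmod\ell$, and consider the
representations $t^\varphi\Ad\rho$.

If $t$ is a root of unity of sufficiently high prime order, then $t^\varphi$
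is nontrivial on every $N_x$. These groups then have no cohomology with
coefficients in $t^\varphi\Ad\rho$. Theorem~\ref{thm:coh}(i), applied to
$N\cap\ker t^\varphi$, gives $H^2(N;t^\varphi\Ad\rho)=0$. Thus the cellular
coboundary into degree two has a minor of full size that is a nonzero
Laurent polynomial in $t$. Its degree and coefficients are bounded. Choose a
bounded integer $t\equiv1\pmod\ell$ at which it does not vanish.

Let $W=\slt(\OO\otimes\Z_{(\ell)})$ with the action $t^\varphi\Ad\rho$. The
minor annihilates $H^2(N;W)$, and hence so does $\ell^e$ for a bounded $e$.
Every class in $H^2(N;W/\ell)$ lifts to $H^2(N;W)$, since $N$ has
cohomological dimension two. Therefore multiplication by $\ell^e$ induces
the zero map
\[
 H^2(N;W/\ell)\longrightarrow H^2(N;W/\ell^{e+1}).
\]
The action of $N$ on $W/\ell$ is trivial, so a basis vector of $W$ embeds
$\F_\ell$ in it. Let $N_1\le N$ be the kernel of the action on
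$W/\ell^{e+1}$. Restrict to $N_1$ and project onto that basis vector. We
find that each class in $H^2(N;\F_\ell)$ dies in $H^2(N_1;\Z/\ell^{e+1})$.
Its restriction to $N_1$ is thus the Bockstein of a homomorphism
$N_1\to\Z/\ell^e$. It vanishes on the intersection of the kernels of all
such homomorphisms, which has bounded index.
\end{proof}

\subsection{The degree of a peripheral isomorphism}

For a nonempty $G$-set $Z$, the relative homology is
\[
 H_j(G,Z;\F_\ell)=H_{j-1}\bigl(G;\ker(\F_\ell[Z]\to\F_\ell)\bigr).
\]
It is functorial in $(G,Z)$, and inner automorphisms act trivially on it. It
fits into a long exact sequence with the homology of $G$ and of the point
stabilizers. An invariant $3$-cocycle on quadruples in $Z$ can be evaluated
on $H_3(G,Z;\F_\ell)$. The group $H_3(\Gamma,X;\F_\ell)$ is the homology of
the compact core relative to its boundary, so it is spanned by the
fundamental class $[M]$.

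\begin{prop}\label{prop:degree}
Given a peripheral isomorphism whose level is large in terms of $n,\ell,b$,
there is $u\in\F_\ell$ such that
\begin{equation}\label{eq:degree}
 [M']=u\,[M]\quad\text{in }H_3(\Gamma_b,X_b;\F_\ell).
\end{equation}
\end{prop}

\begin{proof}
Call an inverse system $(A_b)$ \emph{null} if for each $b$ the map
$A_{b'}\to A_b$ vanishes for some bounded $b'$. Subquotients and extensions
of null systems are null. By Lemma~\ref{lem:good}, the terms
$H_p(\Gamma_b;H_q(\Gamma(b);\F_\ell))$ of the Hochschild--Serre spectral
sequence are null for $q>0$. Hence
$H_j(\Gamma;\F_\ell)\to H_j(\Gamma_b;\F_\ell)$ has null kernel and cokernel
for $j\le3$.

The same holds for a cusp group $P$ and its images in the $\Gamma_b$.
Indeed, \eqref{eq:cong} shows that $P\cap\Gamma(b')$ consists of $\ell$-th
powers of elements of $P\cap\Gamma(b)$, for a bounded $b'$. By the five
lemma, $H_3(\Gamma,X;\F_\ell)\to H_3(\Gamma_b,X_b;\F_\ell)$ has null
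cokernel. The class $[M']$ comes from a large level, so it lies in the image.
\end{proof}

\section{Bloch invariants and holonomy}

\subsection{The classical inputs}

Let $\Pre(F)$ be the pre-Bloch group of a field $F$ with at least $11$
elements. It is generated by symbols $[z]$, for $z\ne0,1$, subject to the
five-term relation. The Bloch group $\Bl(F)$ is the kernel of
$[z]\mapsto z\wedge(1-z)$. After inverting $6$, the cross-ratio, extended by
zero on degenerate quadruples, is an alternating invariant $3$-cocycle on
$\PP^1(F)$ with values in $\Pre(F)$. For a parabolic representation
$\sigma$, let $\beta(\sigma)$ be the value on $2[M]$ of its pullback to $X$.

To compute this value, extend $X\to\PP^1(F)$ equivariantly to the remaining
vertices of the triangulation in Lemma~\ref{lem:model}, and add the
cross-ratios of the tetrahedra. For $\sigma\in\mathcal R$, choose bounded
vectors in general position at those vertices. This gives
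\[
 \beta(\sigma)=2\sum_j\pm[z_j]\ \in\ \Bl(E),
\]
with boundedly many bounded $z_j$. Membership in $\Bl(E)$ is the usual
cancellation over faces \cite{NY,GTZ}; the factor $2$ absorbs the signs of
the cusp vectors. At a large prime this sum reduces to $\beta(\bar\sigma)$.

Let $D$ be the Bloch--Wigner dilogarithm. For each complex place $v$ of $E$,
fix an embedding and let $D_v:\Bl(E)\to\R$ be the resulting homomorphism.
Since $D$ is a bounded function, $|D_v\beta(\sigma)|\le C$. For the given
embedding, $D\beta(\sigma)=2\vol(\sigma)$. We use the following results.
\begin{enumerate}[label=\textup{(K\arabic*)},leftmargin=3em]
\item One has $|\vol(\sigma)|\le\vol(M)$, with equality only if $\sigma$ is
discrete and faithful \cite{Fra}.
\item For a field or local domain $A$ whose residue field has at least $11$
elements, there is a natural surjection $K_3(A)\to\Bl(A)$. If $A$ is a
number field or a finite field, and $\ell$ is an odd prime not dividing its
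number of roots of unity, this map is an isomorphism modulo $\ell$. These
facts are due to Suslin, Hutchinson and Mirzaii; see
\cite[Theorem~1.1]{HMM}.
\item One has $K_3(\OO)=K_3(E)$ \cite{Wei}. For odd $\ell$, the \'etale
Chern class $K_3(E)/\ell\to H^1(E;\mu_\ell^{\otimes2})$ is injective
\cite{Lev,MS}. It is natural for rings containing $1/\ell$, so its values
are unramified away from $\ell$.
\item There is an absolute $\nu\ge4$ such that $\SL_\nu(\OO)\to\SL(\OO)$ is
an isomorphism on integral $H_3$ \cite{vdK}. The space
$H^3(\SL_\nu(\OO);\R)$ has as a basis the Borel classes $\omega_v$, one for
each complex place \cite{Bor}. They come from a continuous class of
$\GL(\C)$ that is additive under block sums and restricts to the volume
class of $\SL_2(\C)$. On Hurewicz images of $K_3(\OO)$, the class $\omega_v$
is a universal nonzero multiple of $D_v$ \cite{Dup}.
\end{enumerate}

\subsection{A lower bound for the regulator}

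\begin{prop}\label{prop:gap}
If $\eta\in\Bl(E)$ and some $D_v(\eta)$ is nonzero, then
$\max_v|D_v(\eta)|\ge1/C$.
\end{prop}

\begin{proof}
Put $G=\GL_\nu(\OO)$ and $d=[E:\Q]$. The ring $\OO$ has a $\Z$-basis of
bounded elements. In this proof a tuple of complex matrices is called
bounded when the absolute values of the entries are.

\emph{A contractible thick part.}
Let $Y$ be the symmetric space of tuples $q=(q_v)$ of positive Hermitian
forms on $\C^\nu$ with $\prod_v\det q_v=1$, and let $q_0$ be the standard
tuple. Each $q$ makes $\OO^\nu$ a Euclidean lattice, and the covolume does
not depend on $q$. Let $Y_\epsilon$ be the set where the shortest nonzero
vector has length at least $\epsilon$. Ash's deformation retraction of $Y$
onto the well-rounded forms, whose shortest vectors span $E^\nu$, never
decreases this length \cite{Ash}. For a well-rounded form, $\nu$ independent
shortest vectors, multiplied by a basis of $\OO$, span a sublattice of full
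rank. Comparing covolumes shows that their length is at least $1/C$. Thus
$Y_\epsilon$ is contractible for $\epsilon\le1/C$.

Its image in $G\backslash Y$ has diameter bounded in terms of $n$ and
$1/\epsilon$. To see this, let $q\in Y_\epsilon$. Minkowski's second theorem
gives a $\Z$-basis of $\OO^\nu$ whose Gram matrix is bounded and has bounded
inverse. Multiplication by a basis element of $\OO$ has bounded operator
norm for $q$, so it has a bounded integer matrix in this basis. There are
boundedly many possibilities for these matrices. If two forms give the same
matrices, the change of basis is $\OO$-linear, and it carries one form to
within bounded distance of the other. The image of $Y_\epsilon$ is thus a
connected union of boundedly many sets of bounded diameter, as required.

\emph{Integral cocycles with bounded values.}
Let $U_r$ be the union of the open balls $B(gq_0,r)$, for $g\in G$. Let
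$\mathcal N_r$ be the subcomplex of the homogeneous bar resolution spanned
by the tuples $(g_0,\ldots,g_j)$ whose balls have a common point. Balls are
convex. By the nerve theorem, $\operatorname{Hom}_G(\mathcal N_r,\Z)$
computes the equivariant cohomology $H_G^*(U_r)$. In degrees at most four,
$\mathcal N_r$ has boundedly many orbits of generators, because the entries
of $g_0^{-1}g_i$ are algebraic integers with bounded conjugates.

Given $r$, choose bounded $1/\epsilon$ and $r'$ such that $Y_\epsilon$ is
contractible and $U_r\subseteq Y_\epsilon\subseteq U_{r'}$. The restriction
$H_G^3(U_{r'})\to H_G^3(Y_\epsilon)=H^3(G)$ is surjective, since its
composite with $H^3(G)\to H_G^3(U_{r'})$ is the identity. By Cramer's rule,
the invariant $3$-cocycles on $\mathcal N_{r'}$ are rationally spanned by
integral ones with bounded values. Each gives a class in $H^3(G;\Z)$ whose
restriction to $\mathcal N_r$ has a bounded representative. Invariant
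cochains on $\mathcal N_r$ extend by zero to the bar resolution, so we may
correct by a coboundary. Hence $H^3(G;\Q)$ is spanned by integral cocycles
$\theta$ whose values on the generators of $\mathcal N_r$ are bounded.

\emph{A cocompact subgroup.}
Choose an odd prime of $E$ of bounded norm. Choose bounded $a,a'\in\OO$
which are respectively a nonsquare unit and a uniformizer at that prime. The
quaternion algebra with $i^2=a$ and $j^2=a'$ is a division algebra. Let
$\Lambda=\OO[i,j]$, and let $H$ be its group of elements of reduced norm
one. Left multiplication embeds $H$ in $\SL_4(\OO)\subseteq G$. Splitting
the algebra at each place by bounded matrices embeds $H$ discretely in
$L=\SL_2(\C)^{d/2}$.

For $g\in L$, Minkowski's theorem gives $0\ne x\in\Lambda$ with $xg$
bounded. The reduced norm $m$ of $x$ is a nonzero integer of $E$ with
bounded conjugates. So $m$ and $(xg)^{-1}$ are bounded, and there are
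boundedly many possible pairs $(m,\,x+m\Lambda)$. If $g,g'$ give the same
pair, then $x^{-1}x'=\bar xx'/m$ belongs to $H$, and $g^{-1}(x^{-1}x')g'$ is
bounded. Since $L$ is connected, $H\backslash L$ has bounded diameter. Choose
a measurable $H$-equivariant map $\phi:L\to H$ with $\phi(g)^{-1}g$ bounded.

\emph{Bounding the coefficients.}
For a homogeneous cochain $\kappa$ of $H$, define a homogeneous cochain of
the abstract group $L$ by
\[
 (\mathcal T\kappa)(g_0,\ldots,g_j)=
 \int_{H\backslash L}\kappa\bigl(\phi(gg_0),\ldots,\phi(gg_j)\bigr)\,dg,
\]
with the invariant probability measure. This is a cochain map. If $\kappa$
is the restriction of a continuous cocycle of $L$, then $\mathcal T\kappa$
is cohomologous to that cocycle: integrate the prism between the tuples
$(gg_i)$ and $(\phi(gg_i))$.

Fix once and for all a $3$-cycle of the abstract group $\SL_2(\C)$ of volume
$V_0\ne0$, for example from a closed hyperbolic manifold. Let $Z_v$ be its
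copy in the factor of $L$ indexed by $v$. The quadruples occurring when
$\mathcal T\kappa$ is evaluated on $Z_v$ lie in $\mathcal N_r$, for some
$r\le C$. Use this $r$ to choose the cocycles $\theta$. By (K4), each
$\theta$ restricts to a class $\sum_va_v\omega_v$ of $\SL_\nu(\OO)$. At each
place, left multiplication is the sum of two standard representations.
Therefore
\[
 2a_vV_0=(\mathcal T\theta)(Z_v),\qquad\text{and so}\qquad|a_v|\le C.
\]

Finally, lift $\eta$ to $K_3(\OO)$, and let $\xi\in H_3(\SL_\nu(\OO);\Z)$ be
the Hurewicz image of the lift. Some $\omega_v$ is nonzero on $\xi$, so
$\xi$ has infinite order in $H_3(G;\Z)$. Thus $\theta(\xi)$ is a nonzero
integer for one of our cocycles, and
$1\le\sum_v|a_v|\,|\omega_v(\xi)|\le C\max_v|D_v(\eta)|$.
\end{proof}

\subsection{Matching primes}

The next lemma is an effective form of the argument in
\cite[Section~4]{CGZ}.

\begin{lem}\label{lem:cheb}
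Let $\ell\ge5$ be unramified in $E$. Suppose we are given fewer than $\ell$
elements $\eta_i\in\Bl(E)\setminus\ell\Bl(E)$, each a bounded sum of bounded
symbols. For every $T$ there is a prime of $E$ with residue field $\F_p$,
where $p>T$ is bounded, at which every $\eta_i$ has nonzero reduction in
$\Pre(\F_p)/\ell$.
\end{lem}

\begin{proof}
Let $\zeta$ be a primitive $\ell$-th root of unity and put
$E^+=E(\zeta+\zeta^{-1})$. This field has degree prime to $\ell$ over $E$,
and its Galois group acts trivially on $\mu_\ell^{\otimes2}$. By (K2) and
(K3), the $\eta_i$ give nonzero characters of that Galois group with values
in $\Z/\ell$. They factor through an elementary abelian $\ell$-extension
$F/E^+$ of bounded degree, unramified away from $\ell$. So $F(\zeta)$, which
is Galois over $E$, has bounded discriminant.

Fewer than $\ell$ hyperplanes cannot cover an $\F_\ell$-vector space. Hence
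some element of
$\operatorname{Gal}(F(\zeta)/E^+)=\operatorname{Gal}(F/E^+)\times\{\pm1\}$
inverts $\zeta$ and lies in the kernel of none of the characters. The
effective Chebotarev theorem \cite{LO} gives a prime $\pp$ of $E$ of degree
one with this Frobenius class, whose norm $p$ is large, bounded and greater
than $T$. Then $p\equiv-1\pmod\ell$.

For each symbol $[z]$ involved, $z$ and $1-z$ are units of the local ring
$\OO_\pp$. As $\OO_\pp^\times$ is a direct summand of $E^\times$, the sum
defining $\eta_i$ lies in $\Bl(\OO_\pp)$. Lift it to $K_3(\OO_\pp)$. By
naturality of the Chern class, the lift has nonzero image in
$K_3(\F_p)/\ell$. Since $\ell\nmid2(p-1)$, this group is
$\Bl(\F_p)/\ell=\Pre(\F_p)/\ell$.
\end{proof}

Fix from now on a prime $\ell$ that is large and bounded in terms of $n$
alone. Call a peripheral isomorphism \emph{adapted} if \eqref{eq:degree}
holds at its own level. It then holds, with the same $u$, at all lower
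levels and after composing with an inner automorphism. A prime $\pp$ of $E$
with residue field $\F_p$ is \emph{matching} if there is
$g\in\SL_2(\overline\F_p)$ such that
\begin{equation}\label{eq:match}
 \bar\rho'(\delta)=\pm g\bar\rho(\gamma)g^{-1}
 \quad\text{whenever $\gamma$ and $\delta$ correspond.}
\end{equation}

\begin{prop}\label{prop:match}
Suppose an adapted isomorphism is given. After possibly replacing $\rho'$ by
its complex conjugate, the following holds for every $T$. If the level is
large in terms of $n$ and $T$, there is a matching prime with $p>T$ and $p$
bounded in terms of $n$ and $T$.
\end{prop}

\begin{proof}
By the box principle, choose integers $0<r\le\sqrt\ell$ and
$|s|\le\sqrt\ell$ with $s\equiv ur\pmod\ell$. For $\sigma\in\mathcal R$ and
$\tau\in\mathcal R'$ put
\[
 \eta_{\sigma,\tau}=r\beta(\tau)-s\beta(\sigma).
\]
If $\eta_{\sigma,\tau}=\ell\eta$ in $\Bl(E)$, then
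$|D_v(\eta)|\le C/\sqrt\ell$ for all $v$, with $C$ independent of $\ell$.
Since $\ell$ is large, Proposition~\ref{prop:gap} makes all these numbers
zero. In that case $r\vol(\tau)=s\vol(\sigma)$. Apply Lemma~\ref{lem:cheb}
to the remaining elements $\eta_{\sigma,\tau}$, and let $\pp$ be the
resulting prime.

The peripheral isomorphism matches cusp groups, cocycles and trace
derivatives. So the partner of $\bar\rho$ is rigid, and is conjugate to
$\bar\tau$ for some $\tau\in\mathcal R'$. The cross-ratio cocycle of
$\bar\rho$ factors through the finite set of cusps at the given level.
Evaluating it on \eqref{eq:degree} gives $\beta(\bar\tau)=u\beta(\bar\rho)$
in $\Pre(\F_p)/\ell$. Thus $\eta_{\rho,\tau}$ reduces to zero. In the same
way the partner of $\bar\rho'$ is conjugate to some $\bar\sigma$, and
$\eta_{\sigma,\rho'}$ reduces to zero. By the choice of $\pp$,
\[
 r\vol(\tau)=s\vol(M),\qquad r\vol(M')=s\vol(\sigma).
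\]
Hence $s\ne0$ and $\vol(\sigma)\vol(\tau)=\vol(M)\vol(M')$. By (K1), $\tau$
is discrete and faithful. It is a sign twist of $\rho'$ if $s>0$, and of the
complex conjugate of $\rho'$ if $s<0$. The integer $s$ does not depend on
$T$.
\end{proof}

We always choose $\rho'$ as in this proposition.

\section{Eisenstein cocycles and short cusps}

\subsection{Two convergent sums}

For distinct cusps $y,z$, and $x\ne y,z$, put
\[
 w_2(y,x)=\br{v_y}{v_x}^{-6},\qquad
 w_3(x)=\bigl(\br{v_y}{v_x}\br{v_z}{v_x}\bigr)^{-3}.
\]
The sum of $|w_2(y,x)|$ over the $P_y$-orbits of cusps $x\ne y$ converges,
and so does the sum of $|w_3(x)|$ over all $x\ne y,z$. If $y,z$ are short,
both sums are at most $C$, and for $R\ge1$
\begin{equation}\label{eq:tails}
 \sum_{\substack{x\in P_y\backslash X\\|\br{v_y}{v_x}|>R}}|w_2(y,x)|
 \le CR^{-2},\qquad
 \sum_{\|v_x\|>R}|w_3(x)|\le CR^{-1/2}.
\end{equation}
To prove this, use coordinates in which
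\begin{equation}\label{eq:coords}
 v_y=(1,0),\qquad z=0,\qquad v_x=c_x\,(x,1).
\end{equation}
Each $P_y$-orbit is a coset of a lattice in $\C$, and has a representative
with $\|v_x\|\le C|c_x|$. So the first estimate follows from
\eqref{eq:count}. For the second, the symmetry between $y$ and $z$ lets us
assume $|x|\ge1/C$. The term is then at most $C|c_x|^{-6}|x|^{-3}$. On one
orbit, the sum of $|x|^{-3}$ over $|x|\ge r\ge1/C$ is at most $C/r$. If
$\|v_x\|>R$, then $|x|\ge\sqrt R$ or $|c_x|\ge\sqrt R/C$. The first estimate
now gives the second. For arbitrary $y,z$ only the constants change.

\subsection{The cocycles}

Let $V$ be the space of binary quartic forms, with
$(\gamma F)(w)=F(\rho(\gamma)^{-1}w)$, and put $f_x=\br{v_x}{\cdot\,}$. Let
$Q=\Gamma/N$ be finite. We regard points of $X_Q$ as $N$-orbits
$O\subset X$. A cocycle $c:N\to V$ has \emph{residue} $r$ at $x$ if
\[
 c(a)(v_x)=r\,t_x(a)\qquad(a\in N_x).
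\]
This depends only on the class of $c$ and on the orbit of $x$. Suppose that
$c$ can be written on $N_y$ as
\begin{equation}\label{eq:local}
 c(a)=(a-1)U_y+\psi_y(a)f_y^4,\qquad U_y\in V .
\end{equation}
Then $\psi_y$ is a homomorphism, unique modulo multiples of $t_y$, and $U_y$
is unique modulo forms divisible by $f_y^3$. For a basis $a_1,a_2$ of $N_y$
define
\[
 S_2(c;y)=\psi_y(a_1)t_y(a_2)-\psi_y(a_2)t_y(a_1).
\]
If \eqref{eq:local} also holds at $z\ne y$, let $S_3(c;y,z)$ be the
coefficient of $f_y^2f_z^2$ in $U_z-U_y$, expanded in the monomials
$f_y^jf_z^{4-j}$. Both numbers depend only on the class of $c$. These
definitions also make sense in characteristic $p>5$, provided $t_y$, $t_z$
and $\br{v_y}{v_z}$ have nonzero reductions.

\begin{prop}\label{prop:eis}
For each $O\in X_Q$ there is a unique class $c_O\in H^1(N;V)$ with residue
$-5$ on $O$ and residue $0$ at all other cusps. It has the form
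\eqref{eq:local} at every $y\notin O$. For distinct $y,z\notin O$,
\[
 S_2(c_O;y)=\pm2\pi i\sum_{x\in N_y\backslash O}w_2(y,x),\qquad
 S_3(c_O;y,z)=-\br{v_y}{v_z}\sum_{x\in O}w_3(x).
\]
The first sign depends only on the orientation of the basis of $N_y$.
\end{prop}

\begin{proof}
For a nonzero vector $e$ not on the line $x$, define the rational function
\[
 F_{x,e}(w)=\frac{\br ew^5}{\br e{v_x}^5\,\br{v_x}w}.
\]
It is homogeneous of degree $4$ in $w$, of degree $0$ in $e$, and of degree
$-6$ in $v_x$. We have $\gamma F_{x,e}=F_{\gamma x,\gamma e}$. A difference
$F_{x,e}-F_{x,e'}$ has no pole, so it belongs to $V$. By compactness of
$\PP^1(\C)$, it is $O(\|v_x\|^{-6})$ as long as the lines $e,e'$ stay a
definite distance from $x$.

Let $F_x=F_{x,e}$ with $e$ Hermitian orthogonal to $v_x$. For fixed
$\gamma$, the form $\gamma F_{\gamma^{-1}x}-F_x$ is $O(\|v_x\|^{-6})$. By
\eqref{eq:count} the series
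\begin{equation}\label{eq:series}
 c_O(\gamma)=\sum_{x\in O}\bigl(\gamma F_{\gamma^{-1}x}-F_x\bigr)
 \qquad(\gamma\in N)
\end{equation}
converges absolutely. Reindexing shows that it is a cocycle.

Fix $y$ and use the coordinates \eqref{eq:coords}, with $w=(s,1)$. Then
$f_y=1$, the space $V$ consists of the polynomials of degree at most four,
and $(aF)(s)=F(s-t_y(a))$ for $a\in N_y$. For $x\ne y,z$,
\begin{equation}\label{eq:difference}
 F_{x,y}=\frac{c_x^{-6}}{x-s},\qquad
 F_{x,z}=\frac{c_x^{-6}s^5}{x^5(x-s)},\qquad
 F_{x,y}-F_{x,z}=c_x^{-6}\sum_{j=0}^4\frac{s^j}{x^{j+1}}.
\end{equation}
Up to a polynomial of size $O(\|v_x\|^{-6})$, the function $F_x$ equals
$F_{x,y}$ when $|x|\le1$ and $F_{x,z}$ when $|x|\ge1$. Hence the
coefficients of $s^2,s^3,s^4$ in $F_x-F_{x,y}$ are absolutely summable over
all $x\ne y$.

Let $A$ be an $N_y$-orbit in $O\setminus\{y\}$, and let $x_0\in A$. Thus
$A=x_0+t_y(N_y)$, and $c_x^{-6}$ has a constant value $c_A$ on $A$. The sum
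$G_A=\sum_{x\in A}F_x$ converges to a meromorphic function of $s$. Let
$\zeta$ be the Weierstrass zeta function of $t_y(N_y)$, with quasiperiods
$\zeta(s+t)-\zeta(s)=\eta(t)$. The poles cancel in
\[
 U_A(s)=G_A(s)+c_A\,\zeta(s-x_0).
\]
The series for $\zeta''$ converges absolutely, and it gives
$U_A''=\sum_{x\in A}(F_x-F_{x,y})''$. Thus $U_A\in V$. The contribution of
$A$ to $c_O(a)$ is
\[
 (a-1)G_A=(a-1)U_A+c_A\,\eta(t_y(a)).
\]
Discard the terms of degree at most one in $U_A$. This changes the last
summand only by a multiple of $t_y$. The remaining polynomials are summable
over $A$, and \eqref{eq:series} converges, so the modified last summands are
summable as well. If $y\notin O$, we obtain \eqref{eq:local} with
\begin{equation}\label{eq:U}
 U_y\equiv\sum_{x\in O}(F_x-F_{x,y})\pmod{1,\,s}.
\end{equation}
Legendre's relation $\eta(t_1)t_2-\eta(t_2)t_1=\pm2\pi i$ gives the formula
for $S_2$. By \eqref{eq:U} at $y$ and at $z$, and by \eqref{eq:difference},
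the coefficient of $s^2$ in $U_z-U_y$ is $\sum_{x\in O}c_x^{-6}x^{-3}$. This
is the formula for $S_3$.

A cocycle of the form \eqref{eq:local} has residue $0$ at $y$. If $y\in O$,
there is one further term $(a-1)F_y$, where $F_y=(s-s_0)^5$ for some $s_0$.
Its leading coefficient is $-5t_y(a)$, so the residue is $-5$. The classes
$c_O$ are therefore independent. By Theorem~\ref{thm:coh}(i) they form a
basis, which proves uniqueness.
\end{proof}

\subsection{Comparing the sums}

Suppose an adapted isomorphism of level $B$ is given. Put $X^1=\Gamma x_1$,
and number the cusps of $M'$ so that $X'^1$ has the same image in $X_B$.
Choose the bases of the groups $N_y$, for $y\in X^1$, by conjugating one
bounded basis. Do the same for $M'$. Then $S_2(c_O;y)$ depends only on $O$
and $\bar y$.

\begin{lem}\label{lem:compare}
Let $Q$ be a common quotient, and let $B$ be large in terms of $n$ and $|Q|$.
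\begin{enumerate}
\item The functions $S_2$ and $S_2'$, on pairs $(\bar y,O)$ of distinct
points of $X^1_Q$, are linearly dependent over $\C$.
\item Suppose that $(y,z)$ and $(y',z')$ are pairs of distinct short cusps,
in $X^1$ and $X'^1$, with the same image in $X_B\times X_B$. Then
$S_3(c_O;y,z)$ and $S_3(c'_O;y',z')$ are linearly dependent functions of
$O\in X_Q^1\setminus\{\bar y,\bar z\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The residue conditions form a linear system of bounded size with bounded
coefficients in $E$. So $c_O$ has a representative with bounded values in
$E$ on generators of $N$, and all the numbers in (i) and (ii) are bounded
elements of $E$. The same holds for the $2\times2$ determinants expressing
linear dependence. It suffices to prove that these determinants vanish at a
large matching prime $\pp$, which exists by Proposition~\ref{prop:match}. At
such a prime the cocycles and the expressions \eqref{eq:local} are integral.
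Also, a class over $\overline\F_p$ with all residues zero vanishes.

Let $g$ be as in \eqref{eq:match}. Define a cocycle of $N'$ by
$c'(\delta)=g\,\bar c_O(\gamma)$ for corresponding $\gamma,\delta$. Suppose
$x$ and $x'$ have the same image in $X_B$. Then the elements of $P_x$
correspond to those of $P'_{x'}$, and the elements of $N_x$ to those of
$N'_{x'}$. Thus $gv_x=\pm\kappa v'_{x'}$ modulo $\pp$, where $\kappa\ne0$
depends only on the $\Gamma$-orbit of $x$. It follows that
$gf_x=\pm\kappa f'_{x'}$, and that $t'_{x'}=\kappa^2t_x$ on corresponding
elements. From now on $\kappa$ is the constant for $X^1$. The cocycle $c'$
has residue $-5\kappa^{-6}$ on $O$ and residue $0$ elsewhere. So its class
is $\kappa^{-6}\bar c'_O$.

Applying $g$ to \eqref{eq:local} gives the corresponding expression for
$c'$, with $gU_y$ in place of $U_y$ and $\kappa^4\psi_y$ in place of
$\psi_y$. In the situation of (ii) we obtain
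$S_3(c'_O;y',z')\equiv\kappa^{10}S_3(c_O;y,z)$.

For (i), observe that $p\nmid|Q|$. By \eqref{eq:cong}, correspondence of
elements induces an isomorphism $N_y\otimes\F_p\to N'_{y'}\otimes\F_p$.
Since the bases were chosen by conjugation, its determinant does not depend
on $y$. Hence $S_2'$ is congruent to a constant multiple of $S_2$.
\end{proof}

\subsection{Matching short cusps}

\begin{prop}\label{prop:pair}
For every $b$, an adapted isomorphism of large level induces one of level
$b$ with the following property, after composition with an inner
automorphism. There are short cusps $z\in X^1$ and $z'\in X'^1$, different
from $y=x_1$ and $y'=x_1'$ respectively, such that $(y,z)$ and $(y',z')$
have the same image in $X_b\times X_b$. The bound on $z,z'$ is independent
of $b$.
\end{prop}

\begin{proof}
The weight $w_2$ is a function on the $\Gamma$-orbits of pairs of distinct
cusps in $X^1$. For a common quotient $Q$, and a $Q$-orbit $\pi$ of pairs of
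distinct points of $X^1_Q$, let $W(\pi)$ be the sum of the weights of the
$\Gamma$-orbits lying over $\pi$. Since $\Gamma$ acts freely on pairs of
distinct cusps, Proposition~\ref{prop:eis} gives
\[
 S_2(c_O;y)=\pm2\pi i\,|\Stab_Q(\bar y,O)|\;W\bigl(Q(\bar y,O)\bigr).
\]
So $W$ and $W'$ are linearly dependent, by Lemma~\ref{lem:compare}(i).

Fix one pair of distinct short cusps in $X^1$, of weight $w_*$. Then
$|w_*|\ge1/C$. Choose $R\le C$ so that the first tail in \eqref{eq:tails} is
less than $|w_*|/2$. By Lemma~\ref{lem:model}(iv), the weights of the orbits
outside this tail are boundedly many bounded algebraic numbers. Choose a
prime at which they are units and distinct weights have distinct reductions.
Choose $Q$ mapping onto $\Gamma_b$, and so that the reduction of $\rho$ at
this prime factors through it. Impose the same condition for $M'$.

The reduction of $\br{v_y}{v_x}^6$ depends only on the $Q$-orbit of
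$(\bar y,\bar x)$. Thus the chosen pair has image $\pi_*$ off the diagonal,
and all orbits over $\pi_*$ outside the tail have weight exactly $w_*$.
Therefore $|W(\pi_*)|\ge|w_*|/2$. We conclude that $\max|W|$ and $\max|W'|$
are at least $1/C$, independently of $b$.

Since $W$ and $W'$ are proportional, these maxima are attained at a common
$\pi$. By \eqref{eq:tails}, on each side some pair over $\pi$ has
determinant of absolute value at most $C$. Translate these pairs to short
pairs $(y,z)$ and $(y',z')$. Their images differ by an element of $Q$, which
gives the inner automorphism.
\end{proof}

\begin{prop}\label{prop:points}
Suppose an adapted isomorphism of level $B$ identifies short pairs as in
Proposition~\ref{prop:pair}. For every $R$ there is $R'$, bounded in terms
of $n$ and $R$ alone, with the following property. Let $Q$ be a common
quotient, with $B$ large in terms of $n,R,|Q|$. Then every $x\in X^1$ with
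$\|v_x\|\le R$ has the same image in $X_Q$ as some $x'\in X'^1$ with
$\|v'_{x'}\|\le R'$. The same holds with $M$ and $M'$ interchanged.
\end{prop}

\begin{proof}
We may assume $x\ne y,z$. Increase $R$ so that on each side the given pair
and at least one further cusp in its orbit have norm at most $R$. On cusps
of norm at most $R$ we have $|w_3|\ge\epsilon=1/(CR^6)$. Choose a bounded
$R_1\ge R$ for which the second tail in \eqref{eq:tails} is less than
$\epsilon/2$ on both sides. Enlarge $Q$ so that it separates the cusps of
norm at most $R_1$ on each side.

Put $W(O)=\sum_{x\in O}w_3(x)$. If $\|v_x\|\le R$, then
$|W(\bar x)|\ge\epsilon/2$. Both $\max|W|$ and $\max|W'|$ lie between
$\epsilon/2$ and $C$. The two functions are proportional, by
Proposition~\ref{prop:eis} and Lemma~\ref{lem:compare}(ii). Hence
$|W'(\bar x)|\ge\epsilon^2/(4C)$. This bound is independent of $Q$, and
\eqref{eq:tails} gives the required $x'$ over $\bar x$.
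\end{proof}

\section{Realization by a discrete isomorphism}

\subsection{Peripheral double cosets}

A cusp determines a group element only up to a peripheral factor. The next
lemma controls that factor. Reduction of $\rho$ is not enough here, because
$\rho$ need not be integral at the primes dividing $m$.

\begin{lem}\label{lem:double}
Let $y=x_1$, and let $z\ne y$ be a short cusp in $X^1$. For every $R$ there
is $R'$, bounded in terms of $n$ and $R$ alone, with the following property.
For every $m$ there is a bounded quotient $Q$ of $\Gamma$ such that, if
$a\in P_y$, if $\gamma$ has length at most $R$, and if $az$ and $\gamma z$
have the same image in $X_Q$, then $a\in a_0P_y^m$ for some $a_0\in P_y$ of
length at most $R'$.
\end{lem}

\begin{proof}
Write $z=\gamma_0y$ with $\gamma_0$ of bounded length, and identify $P_y$
with $\Z^2$ using its bounded basis. Consider the affine variety of
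representations $\sigma:\Gamma\to\SL_2$ such that
\[
 \sigma(a)=\operatorname{diag}\bigl(\chi(a),\chi(a)^{-1}\bigr)
 \quad(a\in P_y),\qquad\sigma(\gamma_0)\infty=1,
\]
and the cusp groups outside the orbit of $y$ have traces $\pm2$. By
Theorem~\ref{thm:coh}(ii), the characters near $\rho$ satisfying the last
condition form a disc. The trace of any nontrivial element of $P_y$ is a
local coordinate at its centre. Away from the centre, $P_y$ has two fixed
points near $y$, and $\gamma_0$ moves them near $z$. After ordering the two
fixed points, there is a unique conjugate in our variety. So the variety has
a component $\mathcal C$ of dimension one on which $\chi(a)$ is nonconstant
for every $a\ne0$.

By elimination $\mathcal C$ has bounded equations, and its reduction at a
prime of large characteristic $p$ is absolutely irreducible. On the smooth
projective model of the reduction, the two basis characters have degree at
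most $d\le C$, with $d$ independent of $p$. Their divisors are linearly
independent. Otherwise $\chi(a)$ would be constant for some
$0<\|a\|_\infty\le d$, and elimination excludes this for large $p$. Choosing
two places with independent valuations and using Cramer's rule gives
\begin{equation}\label{eq:degchi}
 \|a\|_\infty/(2d)\ \le\ \deg\chi(a)\ \le\ 2d\,\|a\|_\infty .
\end{equation}
The rational function $f(\sigma)=\sigma(\gamma)\cdot1$ has degree bounded in
terms of $n$ and $R$ alone.

Put $k=16d$ and take $p>\max(m,k^2)$. Choose a large bounded power $q$ of
$p$ such that the reduction is defined over $\F_q$ and $m\,(k^2)!$ divides
$q-1$. By Weil's bound, the curve has at least $q/2$ smooth $\F_q$-points.
Let $Q$ be the image of $\Gamma$ under the product of the corresponding
representations. For each of them, the equivariant map
$X^1\to\PP^1(\F_q)$ with $y\mapsto\infty$ factors through $X_Q$ and sends
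$z$ to $1$. The hypothesis thus gives $\chi(a)^2=f$ at all these points.

By the box principle there are $1\le r\le k^2$ and $a_1\in\Z^2$ with
\[
 ra\equiv a_1\pmod{q-1},\qquad\|a_1\|_\infty\le(q-1)/k .
\]
The function $\chi(a_1)^2f^{-r}$ equals $1$ at $q/2$ or more points. Its
degree is at most $(q-1)/4+k^2\deg f<q/2$, so it is identically $1$. Now
\eqref{eq:degchi} gives $\|a_1\|_\infty\le dk^2\deg f$, a bound independent
of $m$. Since $r$ divides $q-1$, it divides $a_1$. Put $a_0=a_1/r$. Then
$a\equiv a_0$ modulo $(q-1)/r$, which is a multiple of $m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B} of introduction}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Propositions~\ref{prop:cusps}, \ref{prop:degree} and \ref{prop:pair}
in turn. Each lowers the level, and each reaches a prescribed level from a
bounded one. We may therefore assume that $\Phi$ is adapted, that it
identifies short pairs $(y,z)$ and $(y',z')$, and that its level is still
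large. The inner automorphism introduced in Proposition~\ref{prop:pair}
lifts to $\Delta$, so it does not affect the conclusion.

We claim that there is $R_0\le C$ with the following property. For every
bounded common quotient $Q_0$, each generator $\gamma$ of $\Gamma$ has the
same image in $Q_0$ as an element of $\Delta$ of length at most $R_0$.

Let $m=|Q_0|$, and let $Q$ be a bounded common quotient mapping onto $Q_0$.
The cusps $\gamma y$ and $\gamma z$ are short. By
Proposition~\ref{prop:points} and Lemma~\ref{lem:model}(iv), there are
$\delta_1,\delta_2\in\Delta$ with
\[
 \bar\gamma\bar y=\bar\delta_1\bar y',\qquad
 \bar\gamma\bar z=\bar\delta_2\bar z'\qquad\text{in }X_Q,
\]
and their lengths are at most some $R_1\le C$ that is independent of $Q$. We
may thus take $Q$ to map onto the quotient of $\Delta$ given by
Lemma~\ref{lem:double} for $2R_1$ and $m$. Since $\bar y=\bar y'$, the first
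equality gives $\bar\gamma=\bar\delta_1\bar a$ with $a\in P'_{y'}$. Since
$\bar z=\bar z'$, the second says that $az'$ and $\delta_1^{-1}\delta_2z'$
have the same image. By the lemma, $a$ agrees in $Q_0$ with an element $a_0$
of length at most $C$. The element $\delta_1a_0$ proves the claim. The same
argument applies with $\Gamma$ and $\Delta$ interchanged.

Let $R_2\le C$ bound the lengths of the defining relators of both groups.
Choose $Q_0$ mapping onto $\Gamma_b$, and such that no nontrivial element of
$\Gamma$ or $\Delta$ of length at most $R_0R_2+R_0^2+1$ dies in it. This is
possible by reducing $\rho$ and $\rho'$ at a large prime. The claim assigns
an element $\alpha(\gamma)\in\Delta$ to each generator $\gamma$ of $\Gamma$,
and an element $\alpha'(\delta)\in\Gamma$ to each generator $\delta$ of
$\Delta$. The image of a relator has length at most $R_0R_2$ and dies in
$Q_0$, so it is trivial. Thus $\alpha$ and $\alpha'$ are homomorphisms. For
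the same reason $\alpha'\alpha(\gamma)\gamma^{-1}$ and
$\alpha\alpha'(\delta)\delta^{-1}$ are trivial for all generators. Hence
$\alpha$ is an isomorphism. It agrees with $\Phi$ on $Q_0$, and so at level
$b$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A} of introduction}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $B$ from Theorem~\ref{thm:B} with $b=1$. Suppose $\Gamma$ and $\Delta$
have the same quotients of order at most the bounded number
$\max(|\Gamma_B|,|\Delta_B|)$. Then $\Delta$ maps onto $\Gamma_B$. This map
kills $\Delta(B)$, because $\Gamma_B$ embeds in a product of groups of order
at most $B$. Thus $\Delta_B$ maps onto $\Gamma_B$. By symmetry the two
groups have equal order, so the map is an isomorphism. Theorem~\ref{thm:B}
gives $\Gamma\cong\Delta$, and Mostow--Prasad rigidity gives an isometry.
\end{proof}

\section{Colouring consequences}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
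Clearly (i) implies (ii). The count $N_Q(z;K)$ is the sum over $x\in Q$ of
the coefficient of $x^{-1}z$ in $P_Q^x(K)$, so (ii) implies (iii).

Put $\Gamma=G_K$ and $\Delta=G_L$, and write $\mu,\lambda$ for
$\mu_L,\lambda_L$. We first find a bounded $b$ such that, in $\Delta_b$, the
element $\mu\lambda$ is conjugate to none of the other three elements
$\mu^{\pm1}\lambda^{\pm1}$. The quotient $\Z/3$ of the abelianization
detects the sign of $\mu$. For $\mu\lambda^{-1}$, use a Wirtinger
presentation, in which $\mu$ and $\lambda$ are words of bounded length. By
rigidity and elimination, the holonomy has a conjugate with bounded matrices
on these generators. It also has a bounded first-order deformation
$\tilde\sigma$ with $d_\mu\ne0$. Since
$(t(\mu)+t(\lambda))^2\ne(t(\mu)-t(\lambda))^2$, formula \eqref{eq:commute}
shows that $\tilde\sigma(\mu\lambda)$ and $\tilde\sigma(\mu\lambda^{-1})$
have different traces. The traces remain different at a large prime. This
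gives $b$.

Both complements have ideal triangulations with $O(n)$ tetrahedra. Let $B$
be given by Theorem~\ref{thm:B} for this $b$, and assume (iii) for all
groups of order at most $\max(|\Gamma_B|,|\Delta_B|)$. As in
\cite[Section~3]{BS}, induction over subgroups shows that the counts of
surjective homomorphisms also agree. The proof of Theorem~\ref{thm:A},
keeping track of the marked element, then gives an isomorphism
$\Gamma_B\to\Delta_B$ taking $\mu_K\lambda_K$ to $\mu\lambda$. Let $\alpha$
be the isomorphism supplied by Theorem~\ref{thm:B}.

By Mostow--Prasad rigidity, $\alpha$ is induced by a homeomorphism of the
exteriors. This preserves the longitude slope for homological reasons, and
the meridian slope by \cite{GL}. Thus $\alpha$ takes $(\mu_K,\lambda_K)$ to
a conjugate of $(\mu^{\pm1},\lambda^{\pm1})$. By the choice of $b$, both
signs are positive. The homeomorphism therefore extends to $S^3$, preserving
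the ambient orientation and the direction of the knot. This proves (i).

For the last assertion, regard the conjugacy class of $x\in Q$ as a quandle.
Its number of colourings of $K$ is the size of the class times the number of
homomorphisms $G_K\to Q$ with $\mu_K\mapsto x$. Repeat the argument with the
meridian as the marked element. The sign of $\mu$ is again positive. The two
possible signs of $\lambda$ give $K\simeq L$ and $K\simeq L^\dagger$.
\end{proof}

\end{document}
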